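\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\BL}{\mathbb L}\newcommand{\BQ}{\mathbb Q}\newcommand{\BZ}{\mathbb Z}
\newcommand{\BC}{\mathbb C}\newcommand{\BF}{\mathbb F}\newcommand{\Gm}{\mathbb G_m}
\newcommand{\OO}{\mathcal O}\newcommand{\CM}{\mathcal M}\newcommand{\IC}{\mathrm{IC}}
\newcommand{\sA}{\mathsf A}\newcommand{\sO}{\mathsf O}\newcommand{\sT}{\mathsf T}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\wt}{wt}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Bun}{Bun}
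\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\SO}{SO}

\title[Maximal symplectic Higgs bundles]{Maximal symplectic Higgs bundles:\\ hyperquot spaces and Poincar\'e series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $C$ be a smooth projective curve of genus $g\geqslant 2$. We determine, by an explicit recursion, the Poincar\'e series of the stack of semistable maximal $\Sp(2n,\mathbb R)$-Higgs bundles on $C$, for all $n$ and $g$. The main step is a formula for the Betti numbers of the spaces of flags of subsheaves in a quadric bundle. We show that their generating function is rational in the weight variable and regular at $0$ and $\infty$. It is therefore determined by its residues and by Euler characteristics.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Overview}
Let $C$ be a smooth projective complex curve of genus $g\geqslant2$, with canonical bundle $K$. Maximal representations of $\pi_1(C)$ in $\Sp(2n,\mathbb R)$ form one of the basic families of higher Teichm\"uller spaces \cite{BIW}. Their moduli space is homeomorphic to that of semistable $\Sp(2n,\mathbb R)$-Higgs bundles with Toledo invariant $n(g-1)$. After choosing $K^{1/2}$, the Cayley correspondence \cite{GGM} identifies these Higgs bundles with triples
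\[
(E,\quad b\colon \Sym^2E\to\OO_C,\quad \theta\colon E\to E\otimes K^2).
\]
Here $E$ has rank $n$, the form $b$ is everywhere nondegenerate, $\theta$ is symmetric, and no $\theta$-invariant subbundle has positive degree. Let $\CM_n$ be the stack of such triples. Its cohomology is the gauge-equivariant cohomology of the space of semistable objects, as in Atiyah--Bott \cite{AB}.

The connected components of $\CM_n$ were counted by Gothen \cite{Go} for $n=2$, and by Garc\'ia-Prada--Gothen--Mundet i Riera \cite{GGM} for $n\geqslant3$. In this paper we determine all its rational Betti numbers. We proceed in two steps.
\begin{itemize}
\item[(1)] We compute the Betti numbers of certain hyperquot spaces of quadratic forms on $C$.
\item[(2)] We express the Poincar\'e series of $\CM_n$ in terms of these.
\end{itemize}
The main difficulty is in (1). The cohomology of these spaces involves the families of double covers defined by the discriminants, and stratifications do not reduce it to that of $C$.

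\subsection{Statements of the main results}
We write $[\mathcal X]\in\BQ(\!(v^{-1})\!)$ for the weight series of a stack (see Section \ref{conv}), and we set
\[
\BL=v^2,\qquad \rho=\frac{(1-v)^{2g}}{\BL-1},\qquad
\zeta(t)=\sum_{d\geqslant0}[C^{(d)}]t^d=\frac{(1-vt)^{2g}}{(1-t)(1-\BL t)} .
\]
The series $\rho$ is that of the stack of line bundles of a given degree.

A \emph{type} $\Gamma$ is a list of ranks and degrees for a graded orthogonal bundle $E=\bigoplus_{a\in\BQ}E_a$ of rank $n$, with $E_{-a}=E_a^*$. We require that $E_a=0$ for $|a|>n$, that $|\deg E_a|\leqslant(4g-4)n^2$, and that $\sum\deg E_a=\sum a\rk E_a=0$ on each coset of $\BZ$. There are finitely many types. Let $\Gamma_c$ be the restriction of $\Gamma$ to $c+\BZ$, and put
\[
d(\Gamma)=\sum_{k<0}\Bigl(\chi\bigl((\Sym^2E)_{k+1}\otimes K^2\bigr)-\chi\bigl((\Lambda^2E)_k\bigr)\Bigr).
\]

\begin{thm}[Section \ref{higgs}]\label{A}
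Let $n\geqslant1$, $g\geqslant2$ and $0<\eta<n^{-2}$. There is an identity
\[
\sum_{i\geqslant0}b_i(\CM_n)(-v)^{-i}
=\sum_\Gamma\BL^{d(\Gamma)-(g-1)n(2n+1)}\,\sO_{-\eta}(\Gamma_0)\,\sO_{-\eta}(\Gamma_{1/2})\prod_{0<c<1/2}\sA_{-\eta}(\Gamma_c).
\]
Here $\sA_\tau$ and $\sO_\tau$ are the weight series of the stacks of $\tau$-semistable chains and orthogonal chains. They are obtained from $\zeta$, $\rho$ and the functions $\Phi_N$ below, by induction on the rank, through the formulas \eqref{total}--\eqref{HN} and \eqref{wallA}--\eqref{limit}.
\end{thm}

This is a recursion, not a closed formula. As in \cite{AB}, it contains convergent infinite sums, and one step is a limit of explicit series in $\BQ(\!(v^{-1})\!)$. It concerns the stack, and we make no claim about the singular coarse space.

For $e\in\BZ^n_{\geqslant0}$, let $Q_n(e)$ be the stack of flags of locally free sheaves $U_1\subset\dots\subset U_n$, with $\rk U_i=i$ and $\deg U_i=-e_i$, together with a form $\Sym^2U_n\to\OO_C$ which is generically nondegenerate on every $U_i$. It is a smooth proper Deligne--Mumford stack, so $[Q_n(e)]$ is its signed Poincar\'e polynomial. Set
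\[
Z_n=\sum_e\BL^{-|e|}[Q_n(e)]\,t_1^{e_1}\cdots t_n^{e_n}.
\]
Define rational functions $\Phi_N(z_1,\dots,z_N;v)$ by $\Phi_0=1$, $\Phi_1=2^g$ and
\begin{align}
\Phi_N&=2^{(g-1)N}\!\!\sum_{\epsilon\in\{\pm1\}^N}\prod_{i<j}(\epsilon_iz_i+\epsilon_jz_j)^{2g-2}
+\sum_{i\neq j}\ \sum_{u=\pm z_j/z_i}\frac{u(v-1)\,\Psi_{ij}(u)}{2(u-v)(u-1)},\label{rec}\\
\Psi_{ij}(u)&=z_i^{2g-2}\,\frac{(1-u)^{2g}}{u^2-1}\,\Phi_{N-2}\bigl((z_k)_{k\neq i,j};u\bigr)
\prod_{k\neq i,j}\frac{(z_k^2-uz_i^2)^{2g}}{(z_k^2-z_i^2)(z_k^2-z_j^2)}.\notag
\end{align}

\begin{thm}[Section \ref{proofB}]\label{B}
Put $t_i=z_i^2/z_{i+1}^2$ and $\phi_N=\Phi_N\prod_jz_j^{-(2g-2)(j-1)}$. Then $\phi_N$ is a power series in $t_1,\dots,t_{N-1}$, and
\[
Z_n=2^{-g}\,\phi_{n+1}(t_1,\dots,t_n)\,\phi_n(t_1,\dots,t_{n-1}).
\]
\end{thm}

Formula \eqref{rec} is a partial fraction expansion in $v$. The key point is that there are no poles at $v=0$ and $v=\infty$ (Theorem \ref{regular}).

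\subsection{Relation with earlier work}
\subsubsection{Higgs bundles}
Alessandrini--Collier \cite{AC} described the topology of the maximal components for $n=2$. Wentworth--Wilkin \cite{WW} computed the equivariant Poincar\'e series for the group $\mathrm U(2,1)$. We know of no earlier computation for $\Sp(2n,\mathbb R)$ with $n$ arbitrary.

For $\GL_n(\BC)$, a recursion based on wall-crossing for chains is due to Garc\'ia-Prada, Heinloth and Schmitt \cite{GHS,GH}, and closed formulas to Schiffmann \cite{Sch} and Mellit \cite{Me}. Sections \ref{chains} and \ref{wall} adapt the wall-crossing method, with the self-dual bookkeeping of Young \cite{Yo}. The use of auxiliary flags of very negative degree goes back to Harder \cite{Ha}.

\subsubsection{Multiple Dirichlet series}
The function $\phi_N$ is the weight realisation of a quadratic Weyl group multiple Dirichlet series of type $A_{N-1}$ \cite{CG}. We use Sawin's description of its coefficients by intersection complexes \cite{Sa}, which extends work of Diaconu--Pa\c{s}ol \cite{DP}, and the local functional equations of \cite{Wh,SW}. The factorisation in Theorem \ref{B} has the shape predicted by Jacquet for orthogonal periods, which Chinta--Offen \cite{CO} verified for $\GL_3$ over $\BQ$. We deduce it from an orthogonal analogue of Kuznetsov's smallness theorem \cite{Ku}.

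\subsection{Conventions}\label{conv}
Stacks are over $\BC$ and have affine stabilisers. For a complex $\mathcal K$ of mixed Hodge modules on a stack $\mathcal X$ of finite type, put
\[
[\mathcal X,\mathcal K]=\sum_{i,k}(-1)^i\dim\mathrm{gr}^W_kH^i_c(\mathcal X,\mathcal K)\,v^k,\qquad[\mathcal X]=[\mathcal X,\BQ].
\]
This extends additively to countable unions of strata whose dimensions tend to $-\infty$. Intersection complexes are unshifted, and pure of weight $0$. We fix a point $o\in C$.

We prove some identities by counting points. This means spreading out and reducing to a sufficiently general finite field $\BF_q$, with $q\equiv1\bmod4$, over which $o$ and the $2$-torsion of the Jacobian are rational. The traces of Frobenius over all extensions of $\BF_q$ determine the weight series. In such arguments $v$, $\rho$ and $\zeta$ stand for $\sqrt q$ and the corresponding point counts.

\section{Chains}\label{chains}
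\subsection{Extensions}
Let $L$ be $K^2$ or $\OO_C$. A \emph{chain} $X$ consists of finitely many vector bundles $X_a$, indexed by a coset of $\BZ$ in $\mathbb R$, and maps $X_a\to X_{a+1}\otimes L$. Its \emph{class} is the list of ranks and degrees. Subchains are saturated. The groups $\Ext^i(X,Y)$ are the hypercohomology of
\[
\textstyle\bigoplus_a X_a^*\otimes Y_a\longrightarrow\bigoplus_aX_a^*\otimes Y_{a+1}\otimes L,
\]
and $\chi(X,Y)$ is their Euler characteristic.

The dual chain has $(X^\vee)_a=X_{-a}^*$ and the transposed maps. An \emph{orthogonal chain} is a chain $P$ with a symmetric isomorphism $P\cong P^\vee$. Let $\chi_o(X)$ be the Euler characteristic of the complex $(\Lambda^2X)_0\to(\Sym^2X)_1\otimes L$, which is a direct summand of the complex for $(X^\vee,X)$. For classes $\beta_i,\beta,\gamma$, put
\[
\langle\beta_1,\dots,\beta_k\rangle=\BL^{-\sum_{i<j}\chi(\beta_j,\beta_i)},\qquad
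\langle\beta\,|\,\gamma\rangle=\BL^{-\chi(\gamma,\beta)-\chi_o(\beta)}.
\]

\begin{lemma}\label{ext}
\textup{(i)} Consider filtered chains whose graded pieces $X_1,\dots,X_k$ lie in given stacks of classes $\beta_1,\dots,\beta_k$, with $X_1$ the subobject. If $\Ext^2(X_j,X_i)$ always vanishes for $i<j$, then their weight series is $\langle\beta_1,\dots,\beta_k\rangle$ times the product of those of the given stacks.

\textup{(ii)} Consider orthogonal chains with an isotropic subchain $X$, where $X$ and $P'=X^\perp/X$ lie in given stacks of classes $\beta$ and $\gamma$. If $\Ext^2(P',X)$ and $\Ext^2(X^\vee,X)$ always vanish, then the same holds with the factor $\langle\beta\,|\,\gamma\rangle$.
\end{lemma}
\begin{proof}
As in \cite{GHS}, a filtered object is built from its graded object in finitely many steps, each governed by a two-term complex. In (ii) one first chooses the extension $X^\perp$ of $P'$ by $X$, and the remaining step is governed by the complex defining $\chi_o(X)$. When $\mathbb H^2=0$, each step is a torsor under a vector bundle stack of rank $-\chi$.
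\end{proof}

\subsection{Nested chains}\label{nested}
The generic fibre of a chain is a direct sum of interval representations. We call the chain \emph{nested} if, of any two distinct intervals that occur, one lies in the interior of the other. We call it \emph{centred} if all intervals have the same midpoint. Centred chains are nested.

Within a nested family of intervals there are no extensions, and no homomorphisms between distinct intervals. So for chains built from one such family the differential above has torsion cokernel, and $\Ext^2=0$. A subchain is \emph{admissible} if its generic fibre is a direct summand. The admissible subchains given by the isotypic components are the \emph{blocks}.

Take $L=\OO_C$, and let $\sT(\beta)$ be the weight series of all nested chains of class $\beta$. Order the $k$ blocks and filter by their partial sums. Lemma \ref{ext} gives
\begin{equation}\label{total}
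\sT(\beta)=\sum\langle\beta_1,\dots,\beta_k\rangle\prod_j\sT(\beta_j),
\end{equation}
summed over $\beta=\sum\beta_j$ with $\beta_j$ having the ranks of the $j$-th block. The sum is finite, since degrees increase along a block and $\beta$ fixes them at both ends of the outermost one.

A single block is a sequence of injections of bundles of one rank $m$, with colengths $u_a$. The standard formulas for $\Bun_m$ and for Quot schemes \cite{AB,Bi} give
\begin{equation}\label{block}
\sT=\BL^{(m^2-1)(g-1)}\rho\prod_{i=2}^m\zeta(\BL^{-i})\cdot\prod_a\mathrm{Coeff}_{t^{u_a}}\prod_{i=0}^{m-1}\zeta(\BL^it).
\end{equation}

Let $\mu$ be total degree divided by total rank, both computed on a fixed set of indices meeting every interval. Unless stated otherwise we use all indices. Testing semistability on admissible subchains gives a Harder--Narasimhan (HN) theory. The weight series $\sA_\infty(\beta)$ of the semistable locus is determined inductively by
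\begin{equation}\label{HN}
\sT(\beta)=\sum_{\mu(\beta_1)>\dots>\mu(\beta_k)}\langle\beta_1,\dots,\beta_k\rangle\prod_i\sA_\infty(\beta_i),
\end{equation}
where $\beta=\sum\beta_i$ and the $\beta_i$ are built from the intervals of $\beta$.

\section{Hyperquot spaces of quadratic forms}
\subsection{The discriminant map}
The group $G_n=\prod_{i\leqslant n}\GL_i$ acts on
\[
V_n=\bigoplus_{i<n}\Hom(\BC^i,\BC^{i+1})\oplus\Sym^2(\BC^n)^*.
\]
Let $\Delta_i$ be the determinant of the form pulled back to $\BC^i$. By Gram--Schmidt, the set $\prod\Delta_i\neq0$ is a single orbit, with stabiliser $\mu_2^n$.

A point of $Q_n(e)$ is a map $C\to V_n/G_n$ sending the generic point to this orbit. The pullback of the tangent complex is therefore a torsion sheaf $\mathcal T$, of length $2|e|$ by a degree count. Both $R\Gamma(\mathcal T)$ and $R\Gamma(\mathcal T(-o))$ lie in degree $0$. Hence $Q_n(e)$ is smooth of dimension $2|e|$, and the evaluation $\mathrm{ev}\colon Q_n(e)\to V_n/G_n$ at $o$ is smooth.

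Let $R(e)$ be the stack of tuples $(M_i,s_i)$, where $M_i$ is a line bundle of degree $e_i$ and $0\neq s_i\in H^0(M_i^2)$. The divisors $D_i=\operatorname{div}s_i$ make it proper and \'etale over $\prod C^{(2e_i)}$. Taking $M_i=\det U_i^*$ and $s_i=\Delta_i$ defines
\[
\pi\colon Q_n(e)\to R(e).
\]

This map is projective. Indeed, taking minors of the form gives maps $\lambda_j\colon U_n\to M_{j-1}M_j$, where $M_0=\OO_C$ and $s_0=1$. By Jacobi's formula the form equals $\sum\lambda_j^2/s_{j-1}s_j$. The $\lambda_j$ embed $U_i$ in $\bigoplus_{j\leqslant i}M_{j-1}M_j$ with determinant divisor $D_1+\dots+D_i$. So $Q_n(e)$ is the closed locus, in a relative hyperquot scheme \cite{MR}, of such flags on which this rational form is regular.

\subsection{Smallness}
Put $\mathfrak o=\BC[\![T]\!]$. The fibre of $\pi$ over a point with $D_i=\sum_pk_{i,p}\,p$ is a product $\prod_p\Lambda_{k_p}$. Here $\Lambda_k$ parametrises flags of $\mathfrak o$-lattices $U_i$, spanning the standard flag of $\BC(\!(T)\!)^n$ and with standard determinants, on which the form $\mathrm{diag}(T^{k_i-k_{i-1}})$ is integral.

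\begin{prop}\label{small}
We have $\dim\Lambda_k\leqslant\max(0,|k|/2-1)$. In particular $\pi$ is small.
\end{prop}
\begin{proof}
Give $T$ degree $1$ and the $i$-th basis vector degree $(k_i-k_{i-1})/2$. After doubling, this defines a $\Gm$-action on $\Lambda_k$. Take the limit of a general point of an irreducible component. The dimension of the component is at most that of the nonnegative part of the tangent space at the limit, for the appropriate direction of the flow.

At a fixed point $\xi$, each $U_i$ has homogeneous generators, of degrees $\lambda_{i,a}\in\frac12\BZ$. The tangent space embeds in $\mathcal T=V_n(\mathfrak o)/\mathfrak g_n(\mathfrak o)\xi$, which has dimension $|k|$. Let $P_j$ be the number of generators of $V_n(\mathfrak o)$ of degree $j$, minus that of $\mathfrak g_n(\mathfrak o)$. Then $\dim\mathcal T_w=-\sum_{l\geqslant1}P_{w+l}$, so
\[
|k|=-\sum_jjP_j,\qquad \dim\mathcal T_{\geqslant0}=-\sum_{j>0}\lfloor j\rfloor P_j .
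\]
Hence $|k|-2\dim\mathcal T_{\geqslant0}=\mathsf E+\dim\mathcal T_{-1/2}$, where
\[
\mathsf E=\sum_j|j|P_j=\sum_{i<n}\sum_{a,b}|\lambda_{i+1,b}-\lambda_{i,a}|+\sum_{a\leqslant b}|\lambda_{n,a}+\lambda_{n,b}|-\sum_{i\leqslant n}\sum_{a,b}|\lambda_{i,a}-\lambda_{i,b}| .
\]
If $\mathsf E\geqslant2$ we are done.

For $s>0$, let $p_i$ and $m_i$ be the numbers of $\lambda_{i,a}$ that are $>s$ and $<-s$, with $p_0=m_0=0$. Put $\psi(d)=d(d-1)$. Writing each absolute value as the length of an interval gives
\[
\mathsf E=\int_0^\infty\Bigl(\sum_{i=1}^n\bigl(\psi(p_i-p_{i-1})+\psi(m_i-m_{i-1})\bigr)+p_n+m_n+(p_n-m_n)^2\Bigr)ds .
\]
The integrand is even, and constant between consecutive points of $\frac12\BZ$. It is at least $2$ if some $p_i$ or $m_i$ is nonzero.

Suppose $\mathsf E<2$. Then all $\lambda_{i,a}$ lie in $\{0,\pm\frac12\}$, and the integrand is at most $2$ on $(0,\frac12)$. With $s$ in this interval,
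\[
-\dim\mathcal T_{\geqslant0}=P_1=\sum_{i<n}m_i(p_{i+1}-p_i)+m_n\Bigl(\frac{m_n+1}2-p_n\Bigr).
\]
If all $p_i$ or all $m_i$ vanish, this is nonnegative. Otherwise the bound on the integrand forces $p_n=m_n=1$ and $(p_i)$ nondecreasing, and it is again nonnegative. So $\mathcal T_{\geqslant0}=0$.

Finally, the stratum of $R(e)$ with nonzero multiplicities $(k_p)$ has codimension $\sum_p(|k_p|-1)$, which gives smallness.
\end{proof}

\subsection{A product formula}
If $s$ is a section of the square of a line bundle and $D$ is a divisor on which $s$ does not vanish, let $\chi_s(D)$ be the norm along $D$ of the double cover $\sqrt s$. In families this is a local system of rank one. Quadratic reciprocity gives $\chi_s(\operatorname{div}s')\cong\chi_{s'}(\operatorname{div}s)$.

For $e\in\BZ^m_{\geqslant0}$, let $\IC$ be the intersection complex of $\bigotimes_{i<m}\chi_{s_i}(D_{i+1})$ on $R(e)$. Put
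\[
W_m=\sum_e\BL^{-|e|}[R(e),\IC]\,t^e .
\]
Until Section \ref{proofB} we \emph{define} $\phi_0=1$ and $\phi_N=2^{-g(N-2)}W_{N-1}$. We define $\Phi_N$ from $\phi_N$ by the relation in Theorem \ref{B}.

\begin{prop}\label{product}
We have $Z_n=2^{-g}\phi_{n+1}\phi_n$ and $Z_N|_{t_N=0}=\phi_N^2$.
\end{prop}
\begin{proof}
Suppose that $\sum D_i$ is reduced. At a point of $D_n$ there is one flag of lattices. At a point of $D_i$ with $i<n$ there are two. They are given by the isotropic lines in the discriminant plane of the orthogonal lattice, that is, by the square roots of $-s_{i-1}s_{i+1}$.

Let $\widetilde R\to R(e)$ be the finite map parametrising decompositions $D_i=A_i+B_i$ into effective divisors, with $B_n=0$. Decompose $\pi_*\BQ$ generically into characters. By Proposition \ref{small}, $\pi_*\BQ$ is the direct image from $\widetilde R$ of the intersection complex of
\begin{equation}\label{locsys}
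\bigotimes_{|i-j|=1,\ j\equiv n\ (2)}\chi_{s_j}(A_i)\otimes\chi_{s_i}(B_j).
\end{equation}

We count points. Twisting $(M_j,s_j)$ by $\eta\in H^1(C,\mu_2)=\Hom(\Pic C,\pm1)$ multiplies the trace by $\eta(A_{j-1}+A_{j+1})$ if $j\equiv n$, and by $\eta(B_{j-1}+B_{j+1})$ otherwise. Sum over these twists, and use descending induction on $j$ together with $A_j+B_j\in2\Pic C$. We find that only points with all $A_i,B_i\in2\Pic C$ contribute.

These are the points in the image of the \'etale maps $R(a)\times R(b)\to\widetilde R$ given by $s_i=s_i^As_i^B$, where $a$ has length $n$ and $b$ has length $n-1$. Each nonempty fibre has mass $4^{g(n-1)}$. In the pullback of \eqref{locsys}, the factors $\chi_{s_j^B}(A_i)$ and $\chi_{s_i^A}(B_j)$ cancel by reciprocity. So the intersection complex pulls back to $\IC\boxtimes\IC$, and
\[
Z_n=4^{-g(n-1)}W_nW_{n-1}.
\]
This is the first identity. The second follows from $W_N|_{t_N=0}=4^gW_{N-1}$.
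\end{proof}

\section{Betti numbers of the hyperquot spaces}
In this section $N=m+1$ and $x_i^2=t_i$. For a positive root $\alpha=(i<j)$ we write $x^\alpha=x_i\cdots x_{j-1}$, and likewise $t^\alpha$.

\subsection{Functional equations}
Let $\IC_k$ be the intersection complex of the quadratic Kummer sheaf of $\prod_i\mathrm{Res}(f_i,f_{i+1})$, on the space of monic polynomials $f_1,\dots,f_m$ of degrees $k_1,\dots,k_m$. Let $H(k)$ be the weight polynomial of its stalk at $(T^{k_i})_i$, and put
\[
c(x;v)=\sum_kH(k)v^{-|k|}x^k .
\]
We use the following local functional equation; see \cite[Thm.~1.1]{Sa} with \cite[Ch.~2]{Wh} or \cite[Sec.~4]{SW}.

\begin{theorem}[Sawin, Whitehead]\label{SW}
Fix $i$ and the $k_j$ with $j\neq i$. Put $l=k_{i-1}+k_{i+1}$ and $f(x)=\sum_{k_i}H(k)(x/v)^{k_i}$. If $l$ is even, then $P=(1-x/v)f$ is a polynomial with $P(x)=x^lP(1/x)$. If $l$ is odd, then $f$ is a polynomial with $f(x)=x^{l-1}f(1/x)$. The same holds for traces of Frobenius over $\BF_q$.
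\end{theorem}

Near a point $p$, write $s_i$ as a monic polynomial times a unit. This shows that $\IC$ is \'etale locally the external product of the $\IC_{k_p}$, tensored with a local system of rank one. Its trace function is
\begin{equation}\label{trace}
\prod_pH_p(k_p)\prod_{i<m}\chi_p(s_i)^{k_{i+1,p}}.
\end{equation}
Here $H_p$ is computed over the residue field of $p$, and $\chi_p(s_i)$ is the quadratic character of the leading coefficient of $s_i$ in a fixed uniformiser.

\begin{prop}\label{rational}
The series
\[
c\cdot\prod_{\alpha>0}(1-t^\alpha/\BL)\qquad\text{and}\qquad W_m\cdot\prod_{\alpha>0}(1-\BL t^\alpha)(1-t^\alpha/\BL)
\]
are polynomials in $x$ over $\BQ[v^{\pm1}]$, of degree bounded in terms of $m$ and $g$. The function $\Phi_N$ is symmetric in $z_1,\dots,z_N$.
\end{prop}
\begin{proof}
We sum \eqref{trace} over $(M_i,s_i)$, with weight $(x/v)^{\deg D_i}$, keeping the other data fixed. By Hilbert reciprocity, the sign depends on $s_i$ only through $\prod_p\chi_p(s_{i-1}s_{i+1})^{k_{i,p}}$. The pairs $(M_i,s_i)$ with divisor $D$ have mass $\frac12\sum_\eta\eta(D)$, where $\eta$ runs over $\Hom(\Pic C,\pm1)$.

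For each $\eta$ we obtain an Euler product. By Theorem \ref{SW}, it is the $L$-function of $\chi_{s_{i-1}s_{i+1}}\eta$ at $x/v$, times finitely many reciprocal polynomials in $\pm x^{\deg p}$. This character has order at most $2$, so its root number is $1$, and it ramifies exactly where $l$ is odd. Hence the sum is a function $F(t_i)$ with
\[
F(t_i)=t_i^{\,g-1+e_{i-1}+e_{i+1}}F(1/t_i),
\]
and $(1-\BL t_i)(1-t_i/\BL)F$ is a polynomial.

The substitution $x_i\mapsto x_i^{-1}$, $x_{i\pm1}\mapsto x_ix_{i\pm1}$ permutes the $t^\alpha$ other than $t_i$. So both series in the statement have the following property, the first in the variables $x$ with $\kappa=1$, and the second in the variables $t$ with $\kappa=g+1$. If the exponents $k_j$ with $j\neq i$ are fixed, then finitely many $k_i$ occur, and the least and greatest add up to $k_{i-1}+k_{i+1}+\kappa$.

It follows that the convex hull of the support is stable under the reflections $k_i\mapsto k_{i-1}+k_{i+1}+\kappa-k_i$. These generate an affine action of $S_N$. Its longest element takes the positive orthant to a translate of the negative orthant, so the support is bounded. The equation for $F$ now says that $\Phi_N$ is invariant under $z_i\leftrightarrow z_{i+1}$.
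\end{proof}

In particular $W_m$ is determined by boundedly many coefficients. So one sufficiently general reduction computes all of it.

\subsection{Euler characteristics}
\begin{prop}\label{euler}
At $v=1$, the function $\Phi_N$ equals the first term of \eqref{rec}.
\end{prop}
\begin{proof}
Let $\sum n_kx^k$ be the first polynomial of Proposition \ref{rational} at $v=1$. By Theorem \ref{SW}, the $i$-th reflection multiplies $n_k$ by $(-1)^{k_{i-1}+k_{i+1}}$.

Substitute $x_i=-z_i/z_{i+1}$ and multiply by $z^\delta=\prod z_j^{j-1}$. The result is an antisymmetric Laurent polynomial. If $z^\lambda$ occurs in it, then $\lambda-\delta$ has total $0$ and nonnegative partial sums. For $\lambda$ strictly increasing, this forces $\lambda=\delta$. So the result is the Vandermonde determinant, and
\[
c(x;1)=\prod_{i<j}(1+z_i/z_j)^{-1}.
\]

The Euler characteristic of $\IC$ is the Euler integral of those of its stalks. The geometric fibres of $R(e)\to\prod C^{(2e_i)}$ have $4^{gm}$ points, and their stabilisers act trivially on the stalks because the $D_i$ have even degree. Thus $W_m|_{v=1}$ is $4^{gm}$ times the part of $c(x;1)^{2-2g}$ which is even in every $x_i$. Taking this part amounts to averaging over the sign changes of the $z_i$.
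\end{proof}

\subsection{Residues}
\begin{prop}\label{residue}
For $N\geqslant2$ we have
\[
(1-\BL t_1)\phi_N\big|_{t_1=1/\BL}=\rho\,\BL^{1-g}\,\phi_{N-2}(t_3,\dots,t_{N-1})\prod_{i=2}^{N-1}\zeta(t_2\cdots t_i/\BL).
\]
\end{prop}
\begin{proof}
We compute the double pole of $\phi_N^2=Z_N|_{t_N=0}$ by counting points. Fix $e_2,\dots,e_{N-1}$ and $e_N=0$. Forgetting $U_1$ leaves a centred orthogonal chain
\[
U_2\to\dots\to U_N\to\dots\to U_2^*.
\]
For all but finitely many such chains, $U_2$ has a line subbundle $\ell$ of degree $h>0$. It is unique, and it is isotropic since $\ell^{-2}$ has no sections.

Let $X$ be the admissible subchain generated by $\ell$. For $2\leqslant i<N$, let $u_i$ and $u_i'$ be the colengths of its arrows inside $U_i\to U_{i+1}$ and $U_{i+1}^*\to U_i^*$. Put $\delta_j=\sum_{i\geqslant j}(u_i+u_i')$. Then $\delta_2=e_2$, and $P'=X^\perp/X$ is a point of $Q_{N-2}(e')$, where $e'=(e_j-\delta_j)_{j\geqslant3}$. By Riemann--Roch,
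\[
-\chi(P',X)=\sum_i\bigl((i-2)u_i+(i-1)u'_i\bigr),\qquad-\chi_o(X)=\sum_iu_i .
\]
These add up to $\sum_{j\geqslant2}\delta_j$. By Lemma \ref{ext}, the chains with a given $h$ have mass
\[
\mathsf M=\rho\sum_{u,u'}q^{\sum\delta_j}\,\#Q_{N-2}(e')\prod_i\#C^{(u_i)}\,\#C^{(u_i')},
\]
which does not depend on $h$.

For large $e_1$, the number of $U_1\subset U_2$ of degree $-e_1$ not contained in $\ell$ is
\[
q^{h+e_1+1-g}\,\#C^{(e_1-e_2-h)}.
\]
Only $O(q^{e_1})$ of them are isotropic. So the number of nondegenerate $U_1$ is $0$ for $h>e_1$, and otherwise it is $q^{2e_1}\bigl(\rho q^{2-2g-e_2}+O(q^{h-e_1})\bigr)$. The finitely many remaining chains contribute $O(q^{2e_1})$. Summing over $h$ gives
\[
q^{-2e_1}\#Q_N(e)=e_1\,\rho\,q^{2-2g-e_2}\,\mathsf M+O(1).
\]
Multiply the coefficient of $e_1$ by $\prod_{j\geqslant2}(t_j/q)^{e_j}$ and sum. We obtain the square of the claimed identity. The sign is fixed by setting $t_2=\dots=t_{N-1}=0$ and using $[R(e_1)]=\rho(\BL^{2e_1+1-g}-1)$ for large $e_1$.
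\end{proof}

\subsection{Regularity in the weight variable}
\begin{theorem}\label{regular}
As a rational function of $v$ over $\BQ(t_1,\dots,t_m)$, the series $W_m$ is regular at $v=0$ and at $v=\infty$.
\end{theorem}

We shall split $W_m$ into a local factor at $o$ and a contribution from the affine curve $C\setminus o$. The first vanishes at $v=0$ to an order which compensates for the pole of the second.

Let $G=\GL_1\times\dots\times\GL_m\times\SO_N$ act on $V=\bigoplus_{i\leqslant m}\Hom(\BC^i,\BC^{i+1})$, and let $r$ be the rank of $G$. Let $j\colon V^\circ\to V$ be the inclusion of the open orbit $\prod_{i\leqslant m}\Delta_i\neq0$, and fix $\xi\in V^\circ$.

\begin{lemma}\label{alter}
The map $g\mapsto g^{-1}\xi$ extends to a proper equivariant map $\sigma\colon Y\to V$ with the following properties. The variety $Y$ is smooth, $\sigma^{-1}(V^\circ)=G$, and $Y\setminus G$ is a simple normal crossing divisor with at most $r$ components through any point.
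\end{lemma}
\begin{proof}
Choose a smooth complete toroidal $G\times G$-embedding $\overline G$ on which the map $g\mapsto\mathrm{graph}(g^{-1})\in\mathrm{Gr}(V\oplus V)$ is regular \cite[Sec.~6.2]{BK}. At most $r$ boundary divisors pass through any point of $\overline G$.

The total space of the tautological bundle over $\overline G$ has two projections to $V$. By equivariance, the first is smooth over $V^\circ$, and so is its restriction to every boundary stratum. Let $Y$ be its fibre over $\xi$, and let $\sigma$ be the second projection. Then $Y$ is closed in $\overline G\times V$, so $\sigma$ is proper. Finally $G$ is dense in $Y$ and finite over $V^\circ$, so $\sigma^{-1}(V^\circ)=G$.
\end{proof}

\begin{lemma}\label{weights}
Let $\epsilon\in\{0,1\}^m$. Let $\mathcal K$ be the complex on $R(e)$ obtained by tensoring $\IC$ with $\bigotimes\chi_{s_i}(o)^{\epsilon_i}$ on the locus where no $D_i$ contains $o$, and extending by zero. Then $\mathcal K$ has weights $\geqslant-r/2$.
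\end{lemma}
\begin{proof}
The extension by zero of $\BQ_G$ to $Y$ is resolved by the constant sheaves on the closed boundary strata, so it has weights $\geqslant-r$. Let $\mathcal L$ be the Kummer sheaf of $\prod\Delta_i^{\epsilon_i}$ on $V^\circ$. It is trivial on $G$, so $j_!\mathcal L$ is a summand of the direct image of this extension by $\sigma$. Thus $j_!\mathcal L$ has weights $\geqslant-r$.

On $Q_N(2e,0)$, the map $\mathrm{ev}$ takes values in $V/(\prod\GL_i\times\mathrm O_N)$. It is smooth and $\pi$ is proper, so $\pi_*\mathrm{ev}^*j_!\mathcal L$ has weights $\geqslant-r$. By the proof of Proposition \ref{product}, one summand of this complex is the finite direct image of a complex which is \'etale locally $\mathcal K\boxtimes\mathcal K$. Hence $\mathcal K\boxtimes\mathcal K$ has weights $\geqslant-r$, and the claim follows.
\end{proof}

For $p\in\{0,1\}^m$, let $c_p$ be the sum of the terms of $c$ with $k\equiv p\bmod2$. It is rational by Proposition \ref{rational}. Write $\ord$ for the order of vanishing at $v=0$.

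\begin{lemma}\label{local}
We have $\ord c_p\geqslant r/2$ for every $p$.
\end{lemma}
\begin{proof}
Taking stalks in the description of $\pi_*\BQ$ gives
\[
S:=\sum_pc_p^2=\sum_{k\text{ even}}[\Lambda_{(k,0)}]\,v^{-|k|}x^k .
\]
For even $k$, the space $\Lambda_{(k,0)}$ consists of the cosets $gG(\mathfrak o)$ such that $g^{-1}\xi\in V(\mathfrak o)$ and $\Delta_i(g^{-1}\xi)$ has valuation $k_i$. So $[G]\,S$ is a motivic integral of the invariant volume form over the arcs of $Y$.

Let $E_I$ be the closed boundary strata of $Y$, with $E_\emptyset=Y$. Denef's formula reads
\[
[G]\,S=\sum_I[E_I]\prod_{i\in I}\frac{\BL u_i-1}{1-u_i},
\]
where each $u_i$ is a power of $v$ times a nonconstant monomial in $x$.

We invert $x$ and $v$, following Denef--Meuser \cite{DM}. Each fraction is multiplied by $\BL^{-1}$. A central cocharacter $\lambda$ of $G$ acts on $V$ by scalars of weight one, so $H^*(E_I)=H^*(E_I\cap\sigma^{-1}(0))$. By Poincar\'e duality, $[E_I]$ becomes $\BL^{|I|-\dim G}[E_I\cap\sigma^{-1}(0)]$.

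The right side therefore becomes $\BL^{-\dim G}$ times the integral over the arcs with origin in $\sigma^{-1}(0)$. These are the translates of all arcs by $\lambda(T)$. So that integral is $[G]\,S\prod(x_i/v)^{\deg\Delta_i}$. Now
\[
\sum\deg\Delta_i=\sum2i(N-i)=\dim G,
\]
and inverting $v$ multiplies $[G]$ by $\pm v^{r-3\dim G}$. We obtain
\[
S(1/x;1/v)=\pm v^{-r}S(x;v)\prod x_i^{\deg\Delta_i}.
\]

By Proposition \ref{small}, the coefficients of $S$ have degree $\leqslant0$ in $v$. So $S$ is regular at $v=\infty$, and $\ord S\geqslant r$. A sum of nonzero squares in $\BQ(x)$ is nonzero, so $\ord S=2\min_p\ord c_p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{regular}]
Stratify $R(e)$ by the multiplicities $k$ of the $D_i$ at $o$. Dividing by squares identifies the stratum with one of multiplicities $p\in\{0,1\}^m$, where $p\equiv k$. By \eqref{trace},
\[
W_m=\sum_pc_pW_p^\circ,\qquad W_p^\circ=\sum_dv^{-|d|}[R_{p,d},\IC^{p}]\,x^d .
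\]
Here $R_{p,d}$ is the locus where $D_i=p_io+D_i^\circ$, with $D_i^\circ\subset C\setminus o$ of degree $d_i$. The complex $\IC^p$ is the intersection complex on it whose trace is \eqref{trace} without the factor $H_o$.

The closure of $R_{p,d}$ is proper and \'etale over $\prod C^{(d_i)}$. The extension of $\IC^p$ by zero has the same \'etale local models as the complexes $\mathcal K$, with $\epsilon_i\equiv p_{i-1}+p_{i+1}$. By Lemma \ref{weights}, $H^i_c(R_{p,d},\IC^p)$ has weights $\geqslant i-r/2$.

The coarse space of $R_{p,d}$ is affine of dimension $|d|$. By Artin's theorem, this group vanishes for $i<|d|$. Thus every coefficient of $W_p^\circ$ has order $\geqslant-r/2$.

The minimum of the orders of the coefficients is a valuation on the power series for which it is finite. After clearing denominators, Lemma \ref{local} therefore gives $\ord W_m\geqslant0$. Poincar\'e duality gives $W_m(t;v)=W_m(t;1/v)$, so $W_m$ is also regular at infinity.
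\end{proof}

\subsection{Proof of Theorem \ref{B}}\label{proofB}
By Proposition \ref{rational} and Theorem \ref{regular}, the only possible poles of $\Phi_N$ on the projective $v$-line are simple poles at $u=\pm z_j/z_i$, for $i\neq j$.

Proposition \ref{residue} says that $(1-v^2z_1^2/z_2^2)\Phi_N$ takes the value $\Psi_{12}(u)$ at $v=u=\pm z_2/z_1$. By symmetry, the same holds for all $i\neq j$. Hence
\[
\Phi_N-\sum_{i\neq j}\sum_{u=\pm z_j/z_i}\frac{\Psi_{ij}(u)}{2(1-v/u)}
\]
does not depend on $v$. Evaluating at $v=1$ by Proposition \ref{euler} gives \eqref{rec}. Proposition \ref{product} completes the proof.\qed

\section{Semistable chains}
\subsection{Wall-crossing}\label{wall}
Take $L=K^2$ and $\tau>-1$. Put
\[
\wt X=\sum_aa\rk X_a,\qquad\mu_\tau(X)=\frac{\deg X-\tau\wt X}{\rk X}.
\]
An orthogonal chain is $\tau$-semistable if its underlying chain is. Semistable chains of a given class are bounded \cite{AGS}. Let $\sA_\tau(\beta)$ and $\sO_\tau(\gamma)$ be the weight series of the $\tau$-semistable chains and orthogonal chains. Both equal $1$ on the zero class.

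By Serre duality, $\Ext^2(X,Y)^*=\Hom(Y,X')$, where $X'_a=X_{a-1}\otimes K^{-1}$. We have $\mu_\tau(X')=\mu_\tau(X)-\tau-(2g-2)$. So $\Ext^2(X,Y)=0$ if $X$ and $Y$ are $\tau$-semistable of the same slope.

For given ranks, semistability can change only at rational $\tau$ with denominator of the form $\wt X\rk E-\wt E\rk X$, where $X\subset E$. These values form a discrete set. Let $\tau'$ be slightly larger or slightly smaller than $\tau$. Stratify the $\tau$-semistable objects by their $\tau'$-HN filtrations, which are self-dual in the orthogonal case. Lemma \ref{ext} gives
\begin{align}
\sA_\tau(\beta)&=\sum\langle\beta_1,\dots,\beta_k\rangle\prod_i\sA_{\tau'}(\beta_i),\label{wallA}\\
\sO_\tau(\gamma)&=\sum\langle\beta_1,\dots,\beta_k\rangle\,\langle\beta_1+\dots+\beta_k\,|\,\gamma'\rangle\,\sO_{\tau'}(\gamma')\prod_i\sA_{\tau'}(\beta_i).\label{wallO}
\end{align}
In both sums the slopes $\mu_{\tau'}(\beta_i)$ strictly decrease. In the first, $\sum\beta_i=\beta$ and $\mu_\tau(\beta_i)=\mu_\tau(\beta)$. In the second, $\gamma=\gamma'+\sum(\beta_i+\beta_i^\vee)$ and $\mu_\tau(\beta_i)=0<\mu_{\tau'}(\beta_i)$.

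The sums are finite. Indeed, semistability bounds from above the degree of each truncation $X_{\geqslant a}$ of each piece, and the total of these degrees is fixed. Comparing the two choices of $\tau'$ expresses the change across $\tau$ through classes of smaller rank. It remains to treat large $\tau$.

\begin{lemma}\label{large}
Translate the indices so that the class has $\wt=0$, and suppose that
\[
\tau>\max\Bigl(0,\ 8\sum_a\bigl(a\deg E_a+(4g-4)a^2\rk E_a\bigr)\Bigr).
\]
Then $E$ is $\tau$-semistable if and only if it is centred and semistable in the sense of Section \ref{nested}.
\end{lemma}
\begin{proof}
Let $E$ be $\tau$-semistable. The intervals with midpoint $\leqslant c$ define a subchain. Let $G^c$ be the graded pieces of this filtration. Integrating the semistability inequalities over $c$ gives
\[
\tau\sum_cc^2\rk G^c\leqslant\sum_cc\deg G^c .
\]
The maps $G^c_{c-b}\to G^c_{c+b}\otimes L^{2b}$ are generically isomorphisms. Hence
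\[
\sum_a(a-c)\deg G_a^c\geqslant-(4g-4)\sum_a(a-c)^2\rk G_a^c .
\]
Together these give $\tau\sum c^2\rk G^c\leqslant\sum_a\bigl(a\deg E_a+(4g-4)a^2\rk E_a\bigr)$. Distinct midpoints differ by at least $\frac12$, which would force $\sum c^2\rk G^c\geqslant\frac18$. So $E$ is centred.

If $X\subset E$ has the same slope, then $X\oplus E/X$ is also centred, so $\wt X=0$. Thus the semistable locus is constant in this range of $\tau$. Finally, a subchain of a centred chain has $\wt\geqslant0$, with equality exactly when it is admissible. Letting $\tau\to\infty$ for a fixed chain proves the claim.
\end{proof}

A centred chain with midpoint $0$ has indices in $\frac12\BZ$. Replacing $E_a$ by $E_a\otimes K^{2a}$ makes $L$ trivial, and does not change the degrees of admissible subchains. So for large $\tau$, the series $\sA_\tau$ is given by \eqref{HN}. We write $\sO_\infty$ for its orthogonal analogue, and take $L=\OO_C$ in the rest of this section.

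\subsection{Framed chains}
A centred orthogonal chain $P$ of class $\gamma$ is equivalent to its part $U_1\subset\dots\subset U_k$ in indices $\leqslant0$, with a form on $U_k$ which is generically nondegenerate on each $U_j$. Let $B_j(P)=U_j/U_{j-1}$. This is a coherent sheaf of some rank $m_j$ and degree $\delta_j$, and $m_j$ is the rank of the $j$-th block. The same formula defines an exact functor $B_j$ on all chains centred at $0$.

First suppose that all $m_j\leqslant1$, and denote the stack by $Q(m,\delta)$. Let $j_1<\dots<j_n$ be the indices with $m_j=1$.

\begin{lemma}\label{steps}
Put $t_i=\BL y_{j_i}/y_{j_{i+1}}$, with $y_{j_{n+1}}=1$. Then
\begin{equation}\label{repeat}
\sum_\delta[Q(m,\delta)]\prod_jy_j^{-\delta_j}=Z_n(t)\prod_{\substack{j'<j\\ m_{j'}=1,\ m_j=0}}\zeta\bigl(\BL^{m_{j'+1}+\dots+m_j}\,y_{j'}/y_j\bigr).
\end{equation}
\end{lemma}
\begin{proof}
We use the cell decomposition of hyperquot schemes, as in \cite{Bi,MR}. Fix $U_k$, the form and the generic flag, and choose $U_{k-1},U_{k-2},\dots$ in turn.

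If $U_{j-1}$ has rank $l$, the generic flag filters its saturation in $U_j$ by $l$ line bundles. The subsheaves with given graded pieces, of colengths $u_1,\dots,u_l$, form an affine space of dimension $\sum(l-i)u_i$. So this choice contributes the factor $\prod_{i\leqslant l}\zeta(\BL^{l-i}y_{j_i}/y_j)$. Deleting the steps with $m_j=0$ removes their factors and leaves the others unchanged.
\end{proof}

Now let $\gamma$ be arbitrary. A \emph{$\nu$-frame of length $l$} in a sheaf $B$ is a flag $0=F_0\subset\dots\subset F_l\subset B$ whose quotients $F_i/F_{i-1}$ are line bundles of degree $-\nu$.

Frames can be counted through arbitrary flags. For a sheaf $F$ of rank one, take the alternating sum over $h\geqslant0$ of the spaces of flags $0\subsetneq T_1\subsetneq\dots\subsetneq T_h$ of torsion subsheaves. It is $1$ if $F$ is locally free. Otherwise it is $0$, because the flags ending at the full torsion subsheaf cancel the others. So, in a list of ranks and degrees of successive quotients, a line bundle of degree $-\nu$ may be replaced by the formal sum of strings
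\begin{equation}\label{string}
\mathbf s_\nu=\sum_{h\geqslant0}\ \sum_{u_1,\dots,u_h>0}(-1)^h\Bigl((0,u_1),\dots,(0,u_h),\bigl(1,-\nu-\textstyle\sum u_i\bigr)\Bigr).
\end{equation}

Let $\mathcal F_\nu$ be the stack of chains $P$ of class $\gamma$ with a $\nu$-frame of length $m_j-1$ in each $B_j(P)$ of positive rank, such that the form is generically nondegenerate on the preimage of every $F_i$. It is of finite type. Put
\begin{equation}\label{F}
\mathsf F_\nu(\gamma)=[\mathcal F_\nu]\prod_{m_j\geqslant1}\kappa_j^{-1},\qquad
\kappa_j=\rho^{m_j-1}\,\BL^{(g-1)\binom{m_j-1}2+(m_j-1)(\delta_j+m_j(\nu+1-g))}.
\end{equation}
To compute $[\mathcal F_\nu]$, replace each $(m_j,\delta_j)$ with $m_j\geqslant1$ by $m_j-1$ copies of $\mathbf s_\nu$, followed by $(1,\delta_j+(m_j-1)\nu)$, and apply \eqref{repeat}. Finitely many terms are nonzero, since every member of a flag has degree $\leqslant0$.

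Let $\beta$ be the class of an isotropic admissible subchain $X$. Let $J(\beta)$ be the set of $j$ with $m_j=2$ and $\rk B_j(X)=1$. Let $\mathcal G_\nu(\beta)$ be the stack of centred chains $X$ of class $\beta$ whose HN slopes are all positive, with a $\nu$-frame of length $1$ in $B_j(X^\vee)$ for each $j\in J(\beta)$. Put
\begin{equation}\label{G}
\mathsf G_\nu(\beta)=[\mathcal G_\nu(\beta)]\prod_{j\in J(\beta)}(\kappa_j')^{-1},\qquad\kappa_j'=\rho\,\BL^{\deg B_j(X^\vee)+\nu+1-g}.
\end{equation}
To compute $[\mathcal G_\nu(\beta)]$, insert $\mathbf s_\nu$ into $X^\vee$ at each $j\in J(\beta)$. The refined chains are nested, and we compute their slopes on the original indices. Each refined class then contributes, with its sign, the part of \eqref{HN} in which all slopes are negative.

\subsection{Orthogonal chains for large $\tau$}
If some $m_j$ equals $2$, the generic stabiliser contains $\mathrm O_2$ and the usual HN recursion can diverge. The frames provide a cutoff.

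\begin{prop}\label{prop-limit}
In $\BQ(\!(v^{-1})\!)$ we have
\begin{equation}\label{limit}
\sO_\infty(\gamma)=\lim_{\nu\to\infty}\Bigl(\mathsf F_\nu(\gamma)-\sum_{\substack{\gamma=\beta+\gamma'+\beta^\vee\\ \beta\neq0}}\langle\beta\,|\,\gamma'\rangle\,\mathsf G_\nu(\beta)\,\sO_\infty(\gamma')\Bigr).
\end{equation}
\end{prop}
\begin{proof}
Let $\mathcal P$ be the smooth stack of centred orthogonal chains of class $\gamma$. For $P\in\mathcal P$, let $X$ be the part of the HN filtration with positive slopes, and let $\beta$ be its class. Then $X$ is isotropic and $X^\perp/X$ is semistable.

By Lemma \ref{ext}, the sum in \eqref{limit} together with $\sO_\infty(\gamma)$ is the normalised weight series of the stack $\mathcal F'_\nu$ of chains $P$ with frames in the $B_j(X^\vee)$, $j\in J(\beta)$. We compare $\mathcal F_\nu$ and $\mathcal F_\nu'$ over $\mathcal P$. Below, $O(1)$ is bounded in terms of $\gamma$ and $g$, and $\overline B_j$ is $B_j(P)$ modulo torsion.

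\emph{Step 1: the strata.} The projectors onto the blocks of $P$ have poles bounded by the discriminants. The colengths of the arrows within a block are bounded in the same way. Both bounds pass to admissible subquotients. So in an HN factor of slope $\mu$, every bundle of every block has all its slopes equal to $\mu+O(1)$.

List the HN slopes $\mu_{j,1}\leqslant\dots\leqslant\mu_{j,m_j}$ at which the $j$-th block occurs. They are symmetric about $0$, and they are the slopes of $\overline B_j$ up to $O(1)$. The codimension of the HN stratum is minus the Euler characteristic of the negative part of $(\Lambda^2P)_0\to(\Sym^2P)_1$. Pairs of distinct intervals contribute $O(1)$, so Riemann--Roch gives
\[
\operatorname{codim}=\sum_j\sum_{a<b}\max(0,-\mu_{j,a}-\mu_{j,b})+O(1).
\]
If $m_j\geqslant3$, then $\mu_{j,2}\leqslant0$, and this is at least $|\mu_{j,1}|-O(1)$.

Let $\mathcal U_c$ be the union of the strata with $|\mu_{j,1}|\leqslant c$ whenever $m_j\geqslant3$. Its complement has dimension at most $-c+O(1)$.

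\emph{Step 2: a uniform bound.} Suppose that $B_j(P)$ has a nondegenerate $\nu$-frame, with $\nu$ large. We claim that $\overline B_j$ has all slopes $\geqslant-\nu$. Otherwise its last HN quotient kills $F_{m_j-1}$, and so has rank one. Its dual is a line subbundle of $\overline B_j^{\,*}$ of degree $>\nu$. The dual form takes values in $(\det U_j)^{-2}$, which has fixed degree, so this line is isotropic. Then $F_{m_j-1}$ is degenerate, a contradiction.

Therefore $\dim\Hom(F_{m_j-1},B_j)\leqslant\chi(F_{m_j-1},B_j)+O(1)$. The factor $\kappa_j$ is $\BL^{\chi(F_{m_j-1},B_j)}$ times the weight series of the stack of abstract flags $F_\bullet$. So after normalisation, the fibres of $\mathcal F_\nu\to\mathcal P$ have dimension at most $O(1)$.

The same holds for $\mathcal F_\nu'$, since the frames in a sheaf $B$ of rank one form a space of dimension at most $\deg B+\nu$. Thus the complement of $\mathcal U_c$ contributes terms of dimension at most $-c+O(1)$ to both sides. Moreover $\mathcal F'_\nu$ is of finite type over $\mathcal U_c$, because a frame bounds the slope of its block by $\nu+O(1)$. So the sum in \eqref{limit} converges.

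\emph{Step 3: comparison over $\mathcal U_{\nu/3}$.} Let $j\notin J(\beta)$. The slopes of $\overline B_j$ are at least $-\nu/3-O(1)$. For large $\nu$, the space $\Hom(F_{m_j-1},B_j)$ therefore has dimension $\chi$, and surjects onto the fibres at any $\lfloor\nu/3\rfloor$ general points. A map which is not a nondegenerate frame lands in a proper closed subset of each of these fibres. So the frames contribute $\kappa_j$, up to codimension $\lfloor\nu/3\rfloor$.

Let $j\in J(\beta)$, and consider
\[
0\to B_j(X^\perp)\to B_j(P)\to B_j(X^\vee)\to0 .
\]
The first term is generically an isotropic line. It has bounded torsion, and its degree is bounded below. Hence $\Ext^1(F_1,B_j(X^\perp))=0$ for large $\nu$. The lifts of a frame of $B_j(X^\vee)$ thus form an affine space with weight series $\kappa_j/\kappa_j'$, of dimension at least $\nu-O(1)$.

Every nondegenerate frame of $B_j(P)$ is such a lift. The degenerate lifts lie generically in the other isotropic line, so any two differ by a map to the torsion. They have codimension at least $\nu-O(1)$.

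These descriptions hold in families over each stratum. So the normalised weight series of $\mathcal F_\nu$ and $\mathcal F'_\nu$ differ by terms of dimension at most $-\nu/3+O(1)$.
\end{proof}

\begin{example}
Let $\gamma$ be the class of an orthogonal bundle of rank $2$. Theorem \ref{B} says that $\phi_2$ is the even part of $\zeta(x/v)+(4^g-1)(1-x)^{2g-2}$, where $x^2=t_1$. The sum in \eqref{limit} is $\BL^{g-1}\sum_{d<\nu}\BL^{-d}[C^{(d)}]$. Both it and $\mathsf F_\nu(\gamma)$ grow linearly in $\nu$, and their difference tends to
\[
\frac{(1-v)^{2g}}{2(\BL-1)}+\frac{(1+v)^{2g}}{2(\BL+1)}+(4^g-1)\bigl((1-v)^{2g-2}+(1+v)^{2g-2}\bigr).
\]
This agrees with the classical description of semistable $\mathrm O_2$-bundles by the Jacobian and the Prym varieties.
\end{example}

\section{Maximal Higgs bundles}\label{higgs}
\subsection{A canonical filtration}
Fix $0<\eta<n^{-2}$. An increasing $\mathbb R$-filtration $F$ of $E$ by subbundles is \emph{transversal} if $\theta F_a\subset F_{a+1}\otimes K^2$. Its graded object $\mathrm{gr}\,E=\bigoplus E_a$ is a direct sum of chains. The next lemma is a form of Simpson's filtration \cite{Si}, made unique by minimising a norm in the manner of Kempf.

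\begin{lemma}\label{filtration}
Let $(E,\theta)$ have rank $n$ and degree $0$. There is a unique transversal filtration such that $\mathrm{gr}\,E$ is $(-\eta)$-semistable of slope $0$ and $\wt\mathrm{gr}\,E=0$. The pair $(E,\theta)$ is semistable if and only if all its weights lie in $[-n,n]$.
\end{lemma}
\begin{proof}
Minimise
\[
\sum_aa\deg E_a+\frac\eta2\sum_aa^2\rk E_a=-\int\deg F_a\,da+\frac\eta2\sum_aa^2\rk E_a
\]
over transversal filtrations. The minimum exists for the following reason. There are finitely many possibilities for the ranks of a flag and the inclusions $\theta F\subset F'\otimes K^2$ among its members. For each, the degrees are bounded above, so finitely many degree vectors are maximal. The allowed weights form a closed polyhedron.

Translating all weights shows that $\wt\mathrm{gr}\,E=0$ at a minimum. Lowering the weights of a subchain $X\subset\mathrm{gr}\,E$ by a small amount preserves transversality. This gives $\deg X+\eta\wt X\leqslant0$, which proves existence.

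Let $F$ and $F'$ be two such filtrations, and let $s$ be minimal with $F_a\subset F'_{a+s}$ for all $a$. The identity induces a nonzero map from $\mathrm{gr}_FE$ to a shift of $\mathrm{gr}_{F'}E$, which is semistable of slope $-\eta s$. So $s\leqslant0$. By symmetry, $F=F'$.

Suppose that $(E,\theta)$ is semistable, and that a weight $a$ is followed by a gap larger than $1$. Then $F_a$ is $\theta$-invariant and $\mathrm{gr}_{\leqslant a}E$ is a direct summand. So $\deg F_a=-\eta\wt\mathrm{gr}_{\leqslant a}E>0$, a contradiction. Hence the weights lie in $[-n,n]$.

Conversely, if they lie in $[-n,n]$, then every subchain of $\mathrm{gr}\,E$ has degree at most $\eta n^2<1$. So no invariant subbundle of $E$ has positive degree.
\end{proof}

\subsection{Proof of Theorem \ref{A}}
For a point of $\CM_n$, the filtration of Lemma \ref{filtration} is self-dual, by uniqueness. The graded object consists of two orthogonal chains, on $\BZ$ and on $\frac12+\BZ$, and of a chain and its dual for each $0<c<\frac12$.

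Each of these has $\deg+\eta\wt=0$, so $\deg=\wt=0$. The graded object is itself a semistable Higgs bundle. So consecutive HN slopes of its underlying bundle differ by at most $4g-4$, and $|\deg E_a|\leqslant(4g-4)n^2$. Its class is therefore a type $\Gamma$.

The filtered objects with a given graded object are governed by the complexes
\[
(\Lambda^2E)_k\to(\Sym^2E)_{k+1}\otimes K^2,\qquad k<0 .
\]
Their $\mathbb H^2$ vanishes, since it is dual to a space of maps of semistable Higgs bundles $\mathrm{gr}\,E\to\mathrm{gr}\,E\otimes K^{-1}$. As in Lemma \ref{ext}, we get
\[
[\CM_n]=\sum_\Gamma\BL^{d(\Gamma)}\,\sO_{-\eta}(\Gamma_0)\,\sO_{-\eta}(\Gamma_{1/2})\prod_{0<c<1/2}\sA_{-\eta}(\Gamma_c).
\]
Each factor is reached from large $\tau$ by finitely many uses of \eqref{wallA} and \eqref{wallO}. For large $\tau$ it is given by Lemma \ref{large}, formula \eqref{HN} and Proposition \ref{prop-limit}.

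It remains to pass from weights to Betti numbers. The same vanishing of $\mathbb H^2$ shows that $\CM_n$ is smooth, of dimension $(g-1)n(2n+1)$. It has a good moduli space, with a projective Hitchin map to an affine space \cite[Sec.~2.8]{Sc}. Scaling $\theta$ contracts this affine space to the origin.

Kinjo proves that direct image to a good moduli space preserves purity, for stacks of finite type with affine diagonal \cite[Thm.~1.1]{Ki}. So the direct image of $\BQ$ on the Hitchin base is pure and $\Gm$-equivariant. Its cohomology equals its stalk at the origin, and is therefore pure. By Poincar\'e duality,
\[
[\CM_n]=\BL^{(g-1)n(2n+1)}\sum_ib_i(\CM_n)(-v)^{-i}.
\]
This proves Theorem \ref{A}.\qed

\begin{example}
Write $P$ for the Poincar\'e series in a variable $y$. For $n=2$, the graded objects are the semistable orthogonal bundles and the nonzero maps $M\to M^{-1}K^2$ with $\deg M>0$. Hence
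\[
P(\CM_2)=P(\Bun^{\mathrm{ss}}_{\mathrm O_2})+\sum_{e=0}^{2g-3}P(R(e)).
\]
The constant term is $3\cdot4^g+2g-4$, as in \cite{Go}. For $n=3$ we get
\[
P(\CM_3)=P(\Bun^{\mathrm{ss}}_{\mathrm O_3})+4^g\sum_{d=0}^{4g-5}y^{2d}P(C^{(d)})+4^g\sum_{e=0}^{2g-3}y^{2(3g-3-e)}P(R(e)).
\]
The constant term is $3\cdot4^g$, as in \cite{GGM}. From $n=4$ on, the sum contains quadric bundles of rank at least $2$ with nonempty discriminant, and this is where Theorem \ref{B} is needed.
\end{example}

\end{document}
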